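\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathrm U}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\F}{\mathrm F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hom}{Hom}

\title[Frobenius stability of orthogonal groups]{Frobenius stability of high-dimensional integral orthogonal groups of real rank two}
\author{Claude}
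\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $n\geqslant 300$ every arithmetic subgroup of a rational orthogonal group of signature $(2,n)$ is stable in the Frobenius norm, with a linear rate. This confirms a conjecture of Bader--Lubotzky--Sauer--Weinberger for these groups. They have real rank two and do not have property $(T_2)$, so their stability cannot be deduced from vanishing of cohomology.
\end{abstract}

\maketitle

\section{Introduction}

A group is stable if matrices that almost satisfy its relations are always close to matrices that satisfy them exactly. We measure errors in the Frobenius norm $\|T\|_\F=(\tr T^*T)^{1/2}$. For a finitely presented group $\Gamma=\langle S\mid \mathcal R\rangle$ and a map $\varphi\colon S\to\U(d)$, put
\[
\df(\varphi)=\max_{r\in \mathcal R}\|\varphi(r)-1\|_\F .
\]
The group is \emph{Frobenius stable} if the distance from $\varphi$ to the set of homomorphisms $\Gamma\to\U(d)$ tends to zero with $\df(\varphi)$, uniformly in $d$.

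De Chiffre--Glebsky--Lubotzky--Thom \cite{DGLT} showed that $\Gamma$ is Frobenius stable if $H^2(\Gamma;V)=0$ for every unitary representation $V$. For lattices in simple Lie groups of real rank at least three, Bader--Sauer \cite{BS23} proved this vanishing for all $V$ without non-zero invariant vectors; this is their property $(T_2)$. Bader--Lubotzky--Sauer--Weinberger \cite[Theorem 1.3]{BLSW} deduced that such lattices are Frobenius stable, assuming the congruence subgroup property in the Hermitian case. They conjectured that the same holds for all irreducible lattices of higher rank.

In real rank two, the degree that governs stability is no longer below the rank, and property $(T_2)$ can fail. It fails for the integral orthogonal groups of signature $(2,n)$: Heegner divisors make the second Betti numbers of congruence subgroups arbitrarily large (see \cite{Bru}), and Shapiro's lemma turns this into non-zero cohomology with coefficients in finite-dimensional representations without invariant vectors. We prove the conjecture for these groups when $n$ is large.

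\begin{thm}\label{thm:main}
Let $Q$ be a rational quadratic form of signature $(2,n)$ with $n\geqslant 300$. Let $\Gamma=\langle S\mid \mathcal R\rangle$ be a finitely presented group with a finite-index subgroup isomorphic to an arithmetic subgroup of $\SO(Q)$. Then $\Gamma$ is Frobenius stable. More precisely, there is $C>0$ such that for every $d$ and every $\varphi\colon S\to \U(d)$ with $\df(\varphi)\leqslant 1/C$ there is a homomorphism $\pi\colon\Gamma\to\U(d)$ with
\[
\max_{s\in S}\|\varphi(s)-\pi(s)\|_\F\leqslant C\df(\varphi).
\]
\end{thm}

The theorem applies to $\mathrm O(2,n;\Z)$ and its finite-index subgroups. For odd $n>300$ it applies to every non-uniform lattice in $\SO(2,n)$, by Margulis arithmeticity and the classification of groups of type $B$.

We have not optimised the bound on $n$. The proof does need large Heisenberg subgroups, so it says nothing about cocompact lattices, $\Sp_4(\Z)$ or $\mathrm{SL}_3(\Z)$.

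\medskip

The obstruction to correcting a sequence of approximate representations is a class $\alpha\in H^2(\Gamma;V)$. We show in three steps that it vanishes, although the group containing it need not.

First, the second Chern character of the associated almost flat bundles is both small and integral, and so the cup square of $\alpha$ is zero. The harmonic representative of $\alpha$ has type $(1,1)$. By the Hodge--Riemann relations it therefore suffices to show that its component along the K\"ahler form vanishes.

Second, we use the dimension $d$. In the normalised Hilbert--Schmidt norm the defect is at most $d^{-1/2}$. A Heisenberg subgroup then forces the eigenvalues of unipotent elements to lie near roots of unity of order about $d^{1/n}$. This is small enough that we can raise these elements to arbitrary powers without losing control of the relations between them.

Third, since $-1$ is a sum of four squares modulo every integer, a bounded product of such powers imitates an anti-holomorphic reflection. This reflection changes the sign of the K\"ahler class. Property $T$ and Hecke operators then show that the K\"ahler component of $\alpha$ is zero.

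Several ingredients have earlier sources. Chern classes of almost flat bundles go back to Connes--Gromov--Moscovici \cite{CGM}, and are developed for approximate representations by Dadarlat--Glebe \cite{DG}. The third step is an approximate counterpart of Deligne's theorem \cite{Del} on central extensions, which also enters \cite{BLSW}. Heisenberg subgroups play a related role in Bekka's character rigidity theorem \cite{Bek}. Relations between root subgroups that hold uniformly in their parameters are central to Thom's proof \cite{Tho} that $\mathrm{SL}_d(\Z)$ and $\Sp_{2g}(\Z)$ are flexibly stable in permutations for $d\geqslant6$ and $g\geqslant5$. There the uniformity comes from Kazhdan subgroups centralising the root groups, whereas here it comes from the dimension count.

\section{Obstructions to stability}

\subsection{Conventions}
We write $\|\cdot\|_\op$ and $\|\cdot\|_1$ for the operator norm and the trace norm, and $\|T\|_\HS=d^{-1/2}\|T\|_\F$ for $T\in M_d(\C)$. Let $a$ and $b$ be normal matrices, and suppose that $|f(\lambda)-f(\mu)|\leqslant \ell|\lambda-\mu|$ for all eigenvalues $\lambda$ of $a$ and $\mu$ of $b$. Comparing matrix entries in eigenbases gives
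\begin{equation}\label{eq:lip}
\|f(a)T-Tf(b)\|_\F\leqslant \ell\,\|aT-Tb\|_\F .
\end{equation}
In particular, for a closed set $Z\subset\C$, the $\ell^2$-norm of the distances from the eigenvalues of $a$ to $Z$ is a $1$-Lipschitz function of the normal matrix $a$.

For a map $\varphi\colon\Gamma\to\U(d)$ put
\[
c_\varphi(g,h)=\varphi(g)\varphi(h)\varphi(gh)^{-1}-1 .
\]
A \emph{family of approximate representations} is a set of pairs $(\varphi,\delta)$, with $0<\delta\leqslant1$ and $d$ allowed to vary, such that $\|c_\varphi(g,h)\|_\F=O(\delta)$ for each $g,h\in\Gamma$. We call its members \emph{$\delta$-representations}, and always write
\[
\eps=\delta d^{-1/2}.
\]
Implied constants may depend on the family and on fixed group elements and cycles, but not on the member of the family. Estimates are asserted only for $\delta$ below a threshold of the same kind.

\subsection{The obstruction class}
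Let $(\varphi_k,\delta_k)$ be a sequence in a family, with $\delta_k\to0$, and fix a non-principal ultrafilter. Let $V$ be the ultraproduct of the real Hilbert spaces $(\mathfrak u(d_k),\|\cdot\|_\F)$. Conjugation by the $\varphi_k$ makes $V$ an orthogonal representation of $\Gamma$. As $1+c_{\varphi_k}(g,h)$ is unitary, $c_{\varphi_k}(g,h)$ is skew-Hermitian up to $O(\delta_k^2)$, so
\[
c(g,h)=\big[\delta_k^{-1}c_{\varphi_k}(g,h)\big]_k
\]
is an element of $V$. By associativity, $c$ is a cocycle. Its class $\alpha\in H^2(\Gamma;V)$ is the \emph{obstruction class} of the sequence. It is unchanged if each $\varphi_k(g)$ is altered by $O(\delta_k)$. The following is the argument of \cite{DGLT}.

\begin{prop}\label{prop:dglt}
If $\Gamma$ is finitely presented and all its obstruction classes vanish, then $\Gamma$ satisfies the conclusion of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
We claim that for some $C$, every $\varphi\colon S\to\U(d)$ with $\df(\varphi)\leqslant1/C$ is within $C\df(\varphi)$ of a map $\varphi'$ with $\df(\varphi')\leqslant\frac12\df(\varphi)$. Iterating the claim proves the proposition.

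If the claim is false, take a counterexample $\varphi_k$ for $C=k$ and put $\delta_k=\df(\varphi_k)$. Extend $\varphi_k$ to $\Gamma$ by fixing a word for each element. By hypothesis $c(g,h)=\beta(g)+g\beta(h)-\beta(gh)$ for some $\beta=[\beta_k]\colon\Gamma\to V$. The maps $g\mapsto\exp(-\delta_k\beta_k(g))\varphi_k(g)$ are within $O(\delta_k)$ of $\varphi_k$ on $S$, and have defect $o(\delta_k)$ along the ultrafilter. This is a contradiction.
\end{proof}

\subsection{Negligible cycles}
Let $\zeta=\sum_j a_j[g_j|h_j]$ be a real $2$-cycle in the bar complex of $\Gamma$, so that $\sum_ja_j([g_j]+[h_j]-[g_jh_j])=0$. Put
\[
F_\varphi(\zeta)=\sum_j a_j\,c_\varphi(g_j,h_j).
\]
For a $\delta$-representation, the Cauchy--Schwarz inequality gives $\tr F_\varphi(\zeta)=O(d\eps)$. We are interested in cycles for which this can be improved by a power of $\eps$. Fix $\gamma=1/100$.

\begin{defn}
The cycle $\zeta$ is \emph{negligible} if for every family of approximate representations of $\Gamma$ we have
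\[
\tr F_\varphi(\zeta)=O(d\eps^{1+\gamma})=O\big(\delta^{1+\gamma}d^{(1-\gamma)/2}\big).
\]
\end{defn}

\begin{lemma}\label{lem:transfer}
The image of a negligible cycle under a homomorphism is negligible, and so is its transfer to a finite-index subgroup.
\end{lemma}

\begin{proof}
The first statement is immediate. Let $\Lambda\leqslant\Gamma$ have finite index, and let $\tau\colon\Gamma\times\Gamma/\Lambda\to\Lambda$ be the cocycle given by a choice of coset representatives. The transfer sends $[g|h]$ to $\sum_i[\tau(g,hi)|\tau(h,i)]$. A $\delta$-representation $\varphi$ of $\Lambda$ induces a $\delta$-representation $\psi$ of $\Gamma$ on $\C[\Gamma/\Lambda]\otimes\C^d$ by $\psi(g)(i\otimes v)=gi\otimes\varphi(\tau(g,i))v$. The matrix $c_\psi(g,h)$ is block diagonal with blocks $c_\varphi(\tau(g,hi),\tau(h,i))$. Hence $\tr F_\psi(\zeta)$ is the trace of $F_\varphi$ on the transfer of $\zeta$.
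\end{proof}

\begin{lemma}\label{lem:second}
Let $\psi_1,\psi_2$ be $\delta$-representations of $\Gamma$. Let $T$ be a matrix with $\|T\|_\op=O(1)$ and $\|\psi_2(g)T-T\psi_1(g)\|_\F=O(\delta)$ for each $g$. Then for every $2$-cycle $\zeta$,
\[
\tr\big(TT^*F_{\psi_2}(\zeta)\big)=\tr\big(T^*TF_{\psi_1}(\zeta)\big)+O(\delta^2).
\]
\end{lemma}

\begin{proof}
Put $a(g)=\psi_2(g)T\psi_1(g)^{-1}-T$ and $c_i=c_{\psi_i}(g,h)$. Computing $\psi_2(g)\psi_2(h)T\psi_1(h)^{-1}\psi_1(g)^{-1}$ in two ways gives
\[
a(g)+\psi_2(g)a(h)\psi_1(g)^{-1}=a(gh)+c_2T-Tc_1+O(\delta^2),
\]
where the error is measured in the trace norm. Let $f(g)=\tr(T^*a(g))$. Since $\psi_2(g)^{-1}T\psi_1(g)-T$ and $a(h)$ both have Frobenius norm $O(\delta)$, pairing with $T$ yields
\[
\tr\big(T^*(c_2T-Tc_1)\big)=f(g)+f(h)-f(gh)+O(\delta^2).
\]
The terms involving $f$ cancel when we sum over $\zeta$.
\end{proof}

\section{Negligible cycles and property $T$}

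In this section $\Lambda$ is a group with property $T$ and finite generating set $S$. For a $\delta$-representation $\varphi$ of $\Lambda$ we write
\[
\mathcal D(T)=\Big(\sum_{s\in S}\|[\varphi(s),T]\|_\F^2\Big)^{1/2}.
\]
The next lemma is a form of Kun's method for improving almost invariant sets \cite{Kun}; see \cite{ALT} for a version in the normalised norm. The averaging over spectral projections is due to Connes \cite{Con}.

\begin{lemma}\label{lem:proj}
For every orthogonal projection $p$ there is an orthogonal projection $q$ with
\[
\|q-p\|_\F=O(\mathcal D(p)),\qquad \mathcal D(q)=O(\delta),\qquad \rk q\leqslant2\rk p,
\]
uniformly in $p$.
\end{lemma}

\begin{proof}
By property $T$ there is $C_1$ such that every $1$-cocycle $b$ in an orthogonal representation of $\Lambda$ with $\sum_{s\in S}\|b(s)\|^2\leqslant1$ is the coboundary of a vector of norm less than $C_1$; see \cite{BHV}. We claim that there is $C$ such that, if $\delta\leqslant1/C$ and $\mathcal D(p)\geqslant C\delta$, then some projection $q$ satisfies
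\[
\|q-p\|_\F\leqslant3C_1\mathcal D(p)\quad\text{and}\quad\mathcal D(q)\leqslant\tfrac12\mathcal D(p).
\]
Iterating the claim gives the first two estimates. If then $\rk q>2\rk p$, we have $\|q-p\|_\F^2\geqslant\rk q-\rk p>\|p\|_\F^2$, and we may replace $q$ by $0$.

Suppose the claim fails along a sequence, whose index we suppress, with $\delta\to0$ and $\delta/\mathcal D(p)\to0$. Since $\|p\|_\op\leqslant1$, the formula
\[
g\mapsto\big(\varphi(g)p\varphi(g)^{-1}-p\big)/\mathcal D(p)
\]
defines a $1$-cocycle in the ultraproduct of the spaces of Hermitian matrices. It is a coboundary. So, along the ultrafilter, there are Hermitian matrices $T$ with $\|T-p\|_\F\leqslant C_1\mathcal D(p)$ and $\mathcal D(T)=o(\mathcal D(p))$.

For $t\in[\frac13,\frac23]$ let $q_t$ be the spectral projection of $T$ for $(t,\infty)$. The eigenvalues $\lambda_i$ of $T$ satisfy $\sum_i\operatorname{dist}(\lambda_i,\{0,1\})^2\leqslant\|T-p\|_\F^2$. Hence $\|q_t-p\|_\F\leqslant3\|T-p\|_\F$, and the number $\nu$ of eigenvalues in $(\frac14,\frac34)$ is at most $16\|T-p\|_\F^2$.

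Write $u=\varphi(s)$ in an eigenbasis of $T$. Then
\[
\int_{1/3}^{2/3}\|[u,q_t]\|_\F^2\,dt=\sum_{i,j}|u_{ij}|^2\ell_{ij},
\]
where $\ell_{ij}$ is the length of the part of $[\frac13,\frac23]$ lying between $\lambda_i$ and $\lambda_j$. If neither eigenvalue is in $(\frac14,\frac34)$, then $\ell_{ij}\leqslant2|\lambda_i-\lambda_j|^2$. For the other pairs we use $\ell_{ij}\leqslant|\lambda_i-\lambda_j|$ and the Cauchy--Schwarz inequality. The integral is thus at most
\[
2\mathcal D(T)^2+\sqrt{2\nu}\,\mathcal D(T)=o(\mathcal D(p)^2).
\]
Summing over $s$, we find $t$ with $\mathcal D(q_t)=o(\mathcal D(p))$, a contradiction.
\end{proof}

\begin{prop}\label{prop:invariant}
Let $\alpha\in H^2(\Lambda;V)$ be an obstruction class and let $A\in V^\Lambda$. Then the class $\langle A,\alpha\rangle\in H^2(\Lambda;\R)$ vanishes on every negligible cycle.
\end{prop}

\begin{proof}
Let $\zeta$ be negligible and put $B=\delta^{-1}F_\varphi(\zeta)$, so that $\|B\|_\F=O(1)$; we again suppress the index of the sequence. We must show that $\tr(HB)\to0$ for every Frobenius-bounded sequence of Hermitian matrices $H$ with $\mathcal D(H)\to0$. By \eqref{eq:lip} we may pass to positive and negative parts, and so assume that $H\geqslant0$ and $\|H\|_\F\leqslant1$.

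Let $p_t$ be the spectral projection of $H$ for $(t,\infty)$, and let $r_t=\rk p_t$. Then $H=\int_0^1p_t\,dt$, $r_t\leqslant t^{-2}$, and $\int_0^12tr_t\,dt\leqslant1$. In an eigenbasis of $H$, with eigenvalues $\lambda_i$, every unitary $u$ satisfies
\[
\int_0^12t\,\|[u,p_t]\|_\F^2\,dt=\sum_{i,j}|u_{ij}|^2|\lambda_i^2-\lambda_j^2|\leqslant2\|[u,H]\|_\F .
\]
Therefore $\int_0^1t\,\mathcal D(p_t)^2\,dt\to0$. Let $q_t$ be obtained from $p_t$ by Lemma \ref{lem:proj}.

Suppose $q_t\neq0$, and let $T$ be the inclusion of its range. Let $\psi(g)$ be the unitary part of $T^*\varphi(g)T$. Since $\|[\varphi(g),q_t]\|_\F=O(\delta)$, we have $\|\varphi(g)T-T\psi(g)\|_\F=O(\delta)$. So the maps $\psi$, for all $t$ and all terms of the sequence, form a family of approximate representations. Lemma \ref{lem:second} and the negligibility of $\zeta$ give
\[
|\tr(q_tB)|=\delta^{-1}|\tr F_\psi(\zeta)|+O(\delta)=O\big(\delta^\gamma r_t^{(1-\gamma)/2}\big)=O(\delta^\gamma t^{\gamma-1}).
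\]
Hence $\int_0^1\tr(q_tB)\,dt\to0$.

It remains to compare $q_t$ with $p_t$. Fix $\ell>0$, and write $B=B_t'+B_t''$, where $B_t'$ collects the singular values greater than $\ell t$. As $\|p_t-q_t\|_\op\leqslant1$,
\[
\int_0^1|\tr((p_t-q_t)B_t')|\,dt\leqslant\int_0^\infty\|B_t'\|_1\,dt=\|B\|_\F^2/\ell .
\]
As $p_t-q_t$ has rank at most $3r_t$,
\[
|\tr((p_t-q_t)B_t'')|\leqslant\ell t\sqrt{3r_t}\,\|p_t-q_t\|_\F=O\big(\ell t\sqrt{r_t}\,\mathcal D(p_t)\big).
\]
The integral of this tends to zero by the Cauchy--Schwarz inequality. Thus $\lim|\tr(HB)|=O(1/\ell)$, and $\ell$ was arbitrary.
\end{proof}

\section{A negligible cycle in the orthogonal group}\label{sec:cycle}

From now on $Q$ is as in Theorem \ref{thm:main} and $G$ is the identity component of $\SO(Q)(\R)$. Its symmetric space $X$ is the space of positive definite $2$-planes. It is Hermitian of complex dimension $n$, with invariant K\"ahler form $\kappa$. We also write $\kappa$ for the resulting class in the real cohomology of a discrete subgroup of $G$.

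\subsection{Eichler transformations}
An indefinite rational form in at least five variables is isotropic. So we can split off two hyperbolic planes from $Q$, and then split off copies of $\langle-1\rangle$ until three variables remain. The rational quadratic space therefore contains a lattice $L$ with basis $e_1,f_1,e_2,f_2,b_1,\dots,b_m$, where $m=n-5\geqslant295$, such that
\[
Q\Big(x_1e_1+y_1f_1+x_2e_2+y_2f_2+\sum_i z_ib_i\Big)=x_1y_1+x_2y_2-\sum_iz_i^2 .
\]
Let $\mathrm O(L)$ act trivially on $L^\perp$, and put $\Gamma_0=\mathrm O(L)\cap G$. This is a normal subgroup of $\mathrm O(L)$.

Write $(x,y)=Q(x+y)-Q(x)-Q(y)$. For $e,v\in L$ with $Q(e)=0$ and $(e,v)=0$, the \emph{Eichler transformation}
\[
E(e,v)x=x+(x,e)v-(x,v)e-Q(v)(x,e)e
\]
lies in $\Gamma_0$. It satisfies
\[
E(e,v+v')=E(e,v)E(e,v')\quad\text{and}\quad gE(e,v)g^{-1}=E(ge,gv)
\]
for $g\in \mathrm O(L)$. We call the $\mathrm O(L)$-conjugates of $z_0=E(e_2,e_1)$ \emph{long root elements}.

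Let $L'=\langle e_1,f_1,b_1,\dots,b_5\rangle$. It has the basis
\[
\mathcal B=\{e_1,\ f_1,\ e_1+f_1+b_1,\ \dots,\ e_1+f_1+b_5\}.
\]
Since $E(f_1,b_i)e_1=e_1+f_1+b_i$, the element $E(e,v)$ is a long root element for $e\in\{e_2,f_2\}$ and $v\in\mathcal B$. The same holds with the two hyperbolic planes exchanged.

For the rest of this section, $\varphi$ is a $\delta$-representation of $\Gamma_0$, and $K$ is the least integer with $K^m>2\eps^{-2}$. Since $d\leqslant\eps^{-2}$, we have
\begin{equation}\label{eq:K}
K^m>2d\qquad\text{and}\qquad K=O(\eps^{-2/m}).
\end{equation}

\subsection{The spectrum of a long root element}
Call a unitary \emph{$M$-rational} if all its eigenvalues are roots of unity of order at most $M$. The proof of the next lemma uses Kitaev's phase estimation \cite{Kit}, together with the fact that a $d$-dimensional state cannot reliably encode more than $2d$ messages \cite{Nay}.

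\begin{lemma}\label{lem:heis}
If $g$ is a long root element, then $\varphi(g)$ is within $O(K\eps^{1/4})$ of a $2K$-rational unitary in the norm $\|\cdot\|_\HS$.
\end{lemma}

\begin{proof}
Precomposing $\varphi$ with an automorphism of $\Gamma_0$, we may assume that $g=z_0$. Put
\[
x_i=\varphi(E(e_1,b_i)),\qquad y_i=\varphi(E(e_2,b_i)),\qquad z=\varphi(z_0^2)\qquad(1\leqslant i\leqslant m).
\]
We have $E(e_1,b_i)b_i=b_i+2e_1$. So, up to errors $O(\eps)$ in $\|\cdot\|_\HS$, we have $x_iy_i=y_ix_iz$, and all other pairs of these matrices commute.

Let $t=\eps^{1/4}$ and $R=\lceil64m/t^2\rceil$, and note that $K=O(R)$. Call an eigenvalue $\lambda$ of $z$ \emph{bad} if $|\lambda^j-1|\geqslant t$ for all $1\leqslant j<K$. Let $\beta d$ be the number of bad eigenvalues, counted with multiplicity. We will show that
\begin{equation}\label{eq:beta}
\beta=O(K^2\eps^{1/2}).
\end{equation}
This suffices. Every other eigenvalue is within $O(t)$ of a root of unity of order less than $K$. So the root mean square distance from the eigenvalues of $z$ to such roots is $O(K\eps^{1/4})$. By \eqref{eq:lip} the same holds for $\varphi(z_0)^2$, and we can round the eigenvalues of $\varphi(z_0)$ to roots of unity of order at most $2K$.

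For a multi-index $a$ write $x^a=x_1^{a_1}\cdots x_m^{a_m}$, and similarly for $y$. For $s\in\T^m$ put
\[
D_s=R^{-m/2}\sum_{a\in\{0,\dots,R-1\}^m}s^{-a}x^a .
\]
With respect to Haar probability measure, $\int D_s^*D_s\,ds=1$.

Assume $\beta>0$ and fix $k\in\{0,\dots,K-1\}^m$. Choose $\xi$ uniformly from an orthonormal set of $\beta d$ eigenvectors of $z$ with bad eigenvalues, and let $\lambda$ be its eigenvalue. Then choose $(s,s')\in\T^m\times\T^m$ with probability density $\|D_{s'}y^kD_s\xi\|^2$. Let $1_i$ be the $i$th unit multi-index. Orthogonality of characters gives
\[
\mathbb E\big[s_i'\,\overline{s_i}\,\overline{\lambda^{k_i}}\;\big|\;\xi\big]
=R^{-2m}\sum_{a,a'}\big\langle x^{a'+1_i}y^kx^a\xi,\ x^{a'}y^kx^{a+1_i}z^{k_i}\xi\big\rangle,
\]
where the sum is over $a,a'\in\{0,\dots,R-1\}^m$ with $a_i,a_i'\leqslant R-2$.

The two words in the inner product are equal in the Heisenberg group. We pass from one to the other by moving a single letter $x_i$ to the right, and then moving the $k_i$ letters $z$ so created to the end. This uses $O(KR)$ relations. The difference $W$ of the two words thus has $\|W\|_\HS=O(KR\eps)$, and so $\mathbb E\|W\xi\|^2=O((KR\eps)^2/\beta)$. The real part of the inner product is $1-\frac12\|W\xi\|^2$. It follows that
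\[
\mathbb E\,|s_i'-\lambda^{k_i}s_i|^2\leqslant 4/R+O\big((KR\eps)^2/\beta\big).
\]
Let $\mathcal S_k$ be the event that $|s_i'-\lambda^{k_i}s_i|<t/2$ for all $i$. By Markov's inequality, uniformly in $k$,
\[
\mathbb P(\mathcal S_k)\geqslant\tfrac34-O\big((KR\eps/t)^2/\beta\big)=\tfrac34-O(K^2\eps^{1/2}/\beta).
\]

For fixed $\xi$ and $s$, the events $\mathcal S_k$ describe disjoint sets of $s'$, because $\lambda$ is bad. Also
\[
\|D_{s'}y^kD_s\xi\|\leqslant\|D_{s'}\|_\F\|D_s\xi\|\qquad\text{and}\qquad\int\|D_{s'}\|_\F^2\,ds'=d.
\]
Hence $\sum_k\mathbb P(\mathcal S_k)\leqslant d$. By \eqref{eq:K}, some $k$ has $\mathbb P(\mathcal S_k)<\frac12$, and this proves \eqref{eq:beta}.
\end{proof}

\subsection{Relations for arbitrary powers}
Distinct roots of unity of orders at most $M$ and $M'$ are at distance at least $2/(MM')$. So if $a$ is $M$-rational and $b$ is $M'$-rational, \eqref{eq:lip} gives
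\begin{equation}\label{eq:powers}
\|a^jT-Tb^j\|_\F\leqslant MM'\,\|aT-Tb\|_\F\qquad\text{for all }j\in\Z .
\end{equation}

\begin{lemma}\label{lem:commute}
Let $g_1,\dots,g_r$ be commuting long root elements, with $r\leqslant7$. There are commuting $2K$-rational unitaries $u_1,\dots,u_r$ with $\|u_i-\varphi(g_i)\|_\HS=O(K^{13}\eps^{1/4})$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:heis} provides $u_1$, with error $O(K\eps^{1/4})$. Suppose $u_1,\dots,u_{i-1}$ have been found, with error $O(\eta)$ where $\eta\geqslant K\eps^{1/4}$. Then $\varphi(g_i)$ commutes with them up to $O(\eta)$. Their distinct eigenvalues are at least $1/(2K^2)$ apart, so the orthogonal projection of $\varphi(g_i)$ to their commutant is within $O(K^2\eta)$ of $\varphi(g_i)$. The same is true of a unitary part $u$ of this projection, chosen in the commutant.

By Lemma \ref{lem:heis} and \eqref{eq:lip}, rounding the eigenvalues of $u$ to nearest roots of unity of order at most $2K$ changes $u$ by $O(K^2\eta)$. Let $u_i$ be the result. After at most six steps the error is $O(K^{12}\cdot K\eps^{1/4})$.
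\end{proof}

For $e\in\{e_2,f_2\}$, apply Lemma \ref{lem:commute} to the elements $E(e,v)$ with $v\in\mathcal B$. We obtain a homomorphism $\rho_e\colon L'\to\U(d)$ such that
\begin{equation}\label{eq:rho}
\|\rho_e(v)-\varphi(E(e,v))\|_\HS=O(K^{13}\eps^{1/4})\qquad\text{for each fixed }v\in L'.
\end{equation}
It is a sum of characters from the finite set $\Xi$ of characters of $L'$ of order at most $(2K)^7$. Let $N$ be a common multiple of their orders. We have no useful bound on $N$, and will not need one.

Let $\mathcal G$ consist of the eight elements $E(e_1,b_i)$ and $E(f_1,b_i)$ with $1\leqslant i\leqslant4$. They fix $e_2$ and $f_2$ and preserve $L'$. We have
\[
E(e_1,b_i)=E(e_1,e_2+f_2+b_i)\,E(e_1,e_2)^{-1}E(e_1,f_2)^{-1},
\]
and similarly for $f_1$. By Lemma \ref{lem:commute}, for each $g\in\mathcal G$ there is therefore a $(2K)^3$-rational unitary $U_g$ within $O(K^{13}\eps^{1/4})$ of $\varphi(g)$.

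\begin{lemma}\label{lem:uniform}
For $g\in\mathcal G$ and $e\in\{e_2,f_2\}$ we have
\[
\|U_g^{\,j}\rho_e(v)U_g^{-j}-\rho_e(g^jv)\|_\HS=O(\eps^\gamma),
\]
uniformly in $j\in\Z$ and $v\in L'$.
\end{lemma}

\begin{proof}
Write $U=U_g$ and $\rho=\rho_e$, and let $\Delta_j(v)$ be the quantity to be estimated. Since $\rho$ is a homomorphism,
\begin{equation}\label{eq:subadd}
\Delta_j(v+v')\leqslant\Delta_j(v)+\Delta_j(v')\qquad\text{and}\qquad\Delta_j(-v)=\Delta_j(v).
\end{equation}
For $v\in\mathcal B$, the relation $gE(e,v)g^{-1}=E(e,gv)$ and \eqref{eq:rho} give $\Delta_1(v)=O(K^{13}\eps^{1/4})$. Apply \eqref{eq:powers} with $a=\rho(gv)$, $b=\rho(v)$ and $T=U$. This bounds $\Delta_1$ on all multiples of $v$, at the cost of a factor $O(K^8)$. By \eqref{eq:subadd}, $\Delta_1(v)=O(K^{21}\eps^{1/4})$ uniformly in $v\in L'$.

Write $\rho(v)=\sum_{\chi\in\Xi}\chi(v)P_\chi$, where some of the projections $P_\chi$ may be zero. Define $\Theta\colon\ell^2(\Xi)\to(M_d(\C),\|\cdot\|_\HS)$ by sending the basis vector $\chi$ to $P_\chi$. Let $a$ be conjugation by $U$ on $M_d(\C)$, and let $b$ be the permutation $\chi\mapsto\chi\circ g^{-1}$ of $\Xi$. By Plancherel's theorem on $L'/NL'$,
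\[
\underset{v\in L'/NL'}{\mathbb E}\,\Delta_j(v)^2=\sum_{\chi\in\Xi}\|U^jP_\chi U^{-j}-P_{\chi\circ g^{-j}}\|_\HS^2=\|a^j\Theta-\Theta b^j\|_\F^2 .
\]
The operator $a$ is $(2K)^6$-rational. Since $(g-1)^3=0$, we have $g^{2M}\equiv1$ modulo $M$ for every $M$, and so $b$ is $2(2K)^7$-rational. Now \eqref{eq:powers} gives $\mathbb E\,\Delta_j=O(K^{13}\cdot K^{21}\eps^{1/4})$, uniformly in $j$.

As in \cite[Section 3]{Tho}, we pass from the mean to the supremum by averaging $\Delta_j(v)\leqslant\Delta_j(v+v')+\Delta_j(v')$ over $v'$. By \eqref{eq:K},
\[
\Delta_j(v)=O(K^{34}\eps^{1/4})=O(\eps^{1/4-68/m}).
\]
Finally, $1/4-68/m>1/100$ because $m\geqslant295$.
\end{proof}

\subsection{Reversing the complex structure}
Let $L''=\langle e_1,f_1,b_5\rangle$, and let $\Gamma_1\leqslant\Gamma_0$ be generated by the elements $E(e,v)$ with $e\in\{e_2,f_2\}$ and $v\in L''$. The lattice $L''$ is the lattice of symmetric integer $2\times2$ matrices with the determinant form. Under the isogeny $\Sp_4\to\SO(2,3)$, the generators of $\Gamma_1$ correspond to the upper and lower block unipotent integer matrices, and these generate $\Sp_4(\Z)$. Thus $\Gamma_1$ is the image of $\Sp_4(\Z)$. In particular it has property $T$, and it is an arithmetic subgroup of the orthogonal group of $\langle e_2,f_2\rangle\oplus L''$.

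Let $\theta\in\mathrm O(L)$ be the reflection in $e_1+f_1$. It sends $e_1$ to $-f_1$ and $f_1$ to $-e_1$, and fixes the other basis vectors. So $\theta$ normalises $\Gamma_1$. Since $Q(e_1+f_1)>0$, it acts anti-holomorphically on $X$, and $\theta^*\kappa=-\kappa$.

\begin{lemma}\label{lem:intertwine}
There is a unitary $u\in\U(d)$ such that for each $g\in\Gamma_1$,
\[
\|u\varphi(g)u^{-1}-\varphi(\theta g\theta^{-1})\|_\HS=O(\eps^\gamma).
\]
\end{lemma}

\begin{proof}
By Lagrange's theorem we can write $N-1=w_1^2+w_2^2+w_3^2+w_4^2$. Put $w=\sum_{i=1}^4w_ib_i$, so that $Q(w)\equiv1$ modulo $N$, and let
\[
\sigma=E(e_1,w)\,E(f_1,w)\,E(e_1,w).
\]
Modulo $N$, the map $E(e_1,w)$ fixes $e_1$, sends $f_1$ to $f_1+w-e_1$, and sends $w$ to $w-2e_1$. The same formulae with $e_1$ and $f_1$ exchanged describe $E(f_1,w)$. Hence $\sigma e_1\equiv-f_1$, $\sigma f_1\equiv-e_1$ and $\sigma b_5=b_5$. That is, $\sigma v\equiv\theta v$ modulo $NL'$ for all $v\in L''$.

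The element $\sigma$ is a product of twelve powers $g^{w_i}$ with $g\in\mathcal G$. Let $u$ be the corresponding product of the powers $U_g^{w_i}$. By Lemma \ref{lem:uniform}, for $v\in L''$ and $e\in\{e_2,f_2\}$, the matrix $u\rho_e(v)u^{-1}$ is within $O(\eps^\gamma)$ of $\rho_e(\sigma v)=\rho_e(\theta v)$. Since $\theta E(e,v)\theta^{-1}=E(e,\theta v)$, the estimate \eqref{eq:rho} proves the lemma for the generators of $\Gamma_1$, and hence for each element.
\end{proof}

\begin{prop}\label{prop:cycle}
Every arithmetic subgroup $\Lambda\leqslant G\cap\SO(Q)(\Q)$ has a negligible cycle on which $\kappa$ does not vanish.
\end{prop}

\begin{proof}
The group $\Lambda\cap\Gamma_0$ has finite index in $\Gamma_0$. By Lemma \ref{lem:transfer} it suffices to find such a cycle in $\Gamma_0$.

The vectors $e_1+f_1$, $e_2+f_2$ and $e_1-f_1+e_2-f_2+b_5$ span a copy of the anisotropic form $\langle1,1,-3\rangle$. So $\Gamma_1$ contains a surface group acting cocompactly on a holomorphic disc in $X$. Let $\zeta$ be its fundamental cycle and let $\zeta'$ be the conjugate of $\zeta$ by $\theta$. Then $\kappa(\zeta-\zeta')=2\kappa(\zeta)\neq0$. We show that $\zeta-\zeta'$ is negligible in $\Gamma_0$.

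For $g\in\Gamma_1$ put $\psi_1(g)=\varphi(g)$ and $\psi_2(g)=\varphi(\theta g\theta^{-1})$. Let $u$ be as in Lemma \ref{lem:intertwine}, and apply Lemma \ref{lem:proj} to the $\delta$-representation $\psi_1\oplus\psi_2$ of $\Gamma_1$ and the projection
\[
p=\frac12\begin{pmatrix}1&u^*\\u&1\end{pmatrix},\qquad\mathcal D(p)=O(\eps^\gamma\sqrt d).
\]
Let $T$ be twice the lower left block of the resulting projection. Then $\|T\|_\op\leqslant2$ and $\|T-u\|_\F=O(\eps^\gamma\sqrt d)$, and $T$ satisfies the hypothesis of Lemma \ref{lem:second}. That lemma gives
\begin{align*}
\tr F_\varphi(\zeta-\zeta')&=\tr F_{\psi_1}(\zeta)-\tr F_{\psi_2}(\zeta)\\
&=\tr\big((1-T^*T)F_{\psi_1}(\zeta)\big)-\tr\big((1-TT^*)F_{\psi_2}(\zeta)\big)+O(\delta^2)\\
&=O(\eps^\gamma\sqrt d\,\delta+\delta^2)=O(d\eps^{1+\gamma}).\qedhere
\end{align*}
\end{proof}

\section{Harmonic forms with unitary coefficients}

Let $\Lambda\leqslant G\cap\SO(Q)(\Q)$ be a neat arithmetic subgroup, and put $Y=\Lambda\backslash X$. Let $\overline X$ be the Borel--Serre bordification \cite{BoS}. Then $\overline Y=\Lambda\backslash\overline X$ is a compact manifold with corners, and a classifying space for $\Lambda$. An orthogonal representation $V$ of $\Lambda$ defines a flat bundle on $\overline Y$. For $V$-valued forms, $\langle\omega\wedge\omega'\rangle$ denotes the real form obtained using the inner product of $V$.

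\subsection{The square of an obstruction class}

\begin{prop}\label{prop:square}
Every obstruction class $\alpha\in H^2(\Lambda;V)$ is represented by a closed smooth form $\omega$ on $\overline Y$ such that $\langle\omega\wedge\omega\rangle$ is exact on $\overline Y$.
\end{prop}

\begin{proof}
Choose a smooth compactly supported real function $\chi$ on $\overline X$ such that the functions $\chi_g(x)=\chi(g^{-1}x)$ satisfy $\sum_g\chi_g^2=1$, and put $\mu_g=\chi_g^2$. Let $\tilde c(g_0,g_1,g_2)=g_0\,c(g_0^{-1}g_1,g_1^{-1}g_2)$ be the homogeneous form of the obstruction cocycle. Up to a universal sign, $\alpha$ is represented by
\[
\omega=\sum_{g_0,g_1,g_2}\mu_{g_0}\,d\mu_{g_1}\wedge d\mu_{g_2}\,\tilde c(g_0,g_1,g_2)=\sum_{g,h}d\mu_g\wedge d\mu_h\;c(g,g^{-1}h).
\]
The second equality follows from the cocycle identity and $\sum_g\mu_g=1$.

We will realise $\omega$ as a limit of rescaled curvature forms. Let $\varphi$ be a term of the sequence defining $\alpha$. Since $\Lambda$ is torsion free, we may assume that $\varphi(1)=1$ and $\varphi(g^{-1})=\varphi(g)^{-1}$. For $x\in\overline X$, the matrix
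\[
p_x=\big(\chi_g(x)\chi_h(x)\varphi(g^{-1}h)\big)_{g,h\in\Lambda}
\]
is a self-adjoint operator on $\ell^2(\Lambda;\C^d)$. The map $x\mapsto p_x$ is equivariant for the left regular representation.

Work over a compact subset of $\overline X$ whose interior surjects onto $\overline Y$. Only finitely many $g$ are then involved. The estimates below are in the Frobenius norm, and also hold for derivatives in $x$. Define an isometry $J\colon\C^d\to\ell^2(\Lambda;\C^d)$ by $(Jv)(g)=\chi_g\varphi(g)^{-1}v$. Then $J^*dJ=0$. Put $b(g,h)=c_\varphi(g,g^{-1}h)$ and $p_0=JJ^*$. We have
\[
p=p_0+r,\qquad r=\big(\chi_g\chi_h\,\varphi(g)^{-1}b(g,h)\varphi(h)\big)_{g,h}=O(\delta).
\]
For small $\delta$, the spectral projection $P$ of $p$ for $(\frac12,\infty)$ defines a rank $d$ Hermitian bundle $\mathcal E$ on $\overline Y$, with the connection obtained by projecting the flat one. The Riesz integral gives
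\[
P=p_0+p_0r(1-p_0)+(1-p_0)rp_0+O(\delta^2).
\]
So $\mathcal E$ has the local orthonormal frame
\[
f=PJ(J^*PJ)^{-1/2}=J+(1-p_0)rJ+O(\delta^2).
\]
Using $J^*dJ=0$, we find that the connection form is
\begin{align*}
f^*df&=J^*r\,dJ-dJ^*\,rJ+O(\delta^2)\\
&=\tfrac12\sum_{g,h}(\mu_g\,d\mu_h-\mu_h\,d\mu_g)\,b(g,h)+O(\delta^2).
\end{align*}
The curvature is therefore
\[
\Omega=\sum_{g,h}d\mu_g\wedge d\mu_h\,b(g,h)+O(\delta^2).
\]
It follows that $-\delta^{-2}\tr(\Omega\wedge\Omega)$ converges uniformly to $\langle\omega\wedge\omega\rangle$ along the ultrafilter.

The period of $\tr(\Omega\wedge\Omega)$ over a fixed smooth integral $4$-cycle is $O(\delta^2)$. It also lies in $4\pi^2\Z$, since $2\,\mathrm{ch}_2(\mathcal E)$ is an integral class. So it is zero for small $\delta$. Hence all periods of $\langle\omega\wedge\omega\rangle$ vanish.
\end{proof}

\subsection{Hodge types}
We use the standard $L^2$ Hodge theory of the complete K\"ahler manifold $Y$. A closed $L^2$ form is the sum of an $L^2$ harmonic form and an $L^2$-limit of differentials of compactly supported forms. The decompositions by type and by primitivity preserve $L^2$ harmonic forms. Compact cycles, with real or with twisted coefficients, are Poincar\'e dual to compactly supported closed forms. Hence periods are continuous on closed $L^2$ forms, and a closed $L^2$ form has the same periods as its harmonic part.

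\begin{prop}\label{prop:hodge}
Let $V$ be a separable orthogonal representation of $\Lambda$, and let $\omega$ be a closed smooth $V$-valued $2$-form on $\overline Y$.
\begin{enumerate}
\item The form $\omega$ is square integrable on $Y$. Its harmonic part is $\kappa\otimes A+\omega_0$, where $A\in V^\Lambda$ and $\omega_0$ is primitive of type $(1,1)$.
\item If $A=0$ and $\langle\omega\wedge\omega\rangle$ is exact on $\overline Y$, then $[\omega]=0$ in $H^2(\Lambda;V)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We use Borel's description of the metric near the boundary \cite[\S4]{Bor}. Both the rational and the real rank are two. The positive roots are $s_1\pm s_2$, with multiplicity one, and $s_1,s_2$, with multiplicity $n-2$. Finitely many Siegel sets cover $Y$, and on each of them $s_1-s_2$ and $s_2$ are bounded below. The volume density there is comparable to $e^{-ns_1-(n-2)s_2}$.

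A smooth $1$-form on the Borel--Serre corner is a combination, with bounded coefficients, of the differentials of the corner coordinates and of invariant forms on the unipotent radical. The former have bounded norm and the latter have norm $O(e^{s_1+s_2})$. So a smooth $j$-form on $\overline Y$ has norm $O(e^{j(s_1+s_2)})$. As $n\geqslant7$, smooth forms on $\overline Y$ of degree at most four are integrable on $Y$, and those of degree two are square integrable.

Let $\omega_{\mathrm h}$ be the harmonic part of $\omega$, and suppose that its $(2,0)$-component is non-zero. Let $K_\infty$ be a maximal compact subgroup of $G$, with $\mathfrak p_\C=\mathfrak p^+\oplus\mathfrak p^-$ as usual. The component is an element of $\Hom_{K_\infty}(\wedge^2\mathfrak p^+,\mathcal H)$, where $\mathcal H$ is the unitary representation of $G$ induced from $V\otimes\C$. By Kuga's lemma, it takes values in the subrepresentation on which the Casimir operator vanishes. Disintegrating this subrepresentation, we find an irreducible unitary $\pi$ with vanishing Casimir operator and $\Hom_{K_\infty}(\wedge^2\mathfrak p^+,\pi)\neq0$. Then $H^{2,0}(\mathfrak g,K_\infty;\pi)\neq0$; see \cite[Chapter II]{BW}.

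By Vogan--Zuckerman \cite[Theorem 5.6 and Proposition 6.19]{VZ}, such a $\pi$ is attached to an element $\xi\in i\mathfrak k_\infty$, and its cohomology has Hodge types $(R^++j,R^-+j)$ with $j\geqslant0$. Here $R^+$ and $R^-$ count the positive and the negative eigenvalues of $\xi$ on $\mathfrak p^+$. In our case $\mathfrak k_\infty=\mathfrak{so}(2)\oplus\mathfrak{so}(n)$ and $\mathfrak p^+=\C^n$, so these eigenvalues are symmetric about some $a\in\R$. If $a=0$ then $R^+=R^-$, and otherwise $\max(R^+,R^-)\geqslant n/2>2$. So type $(2,0)$ does not occur.

Being real, $\omega_{\mathrm h}$ therefore has type $(1,1)$. Its contraction with $\kappa$ is an $L^2$ harmonic section, and hence is parallel. This proves (1).

(2) Write $\langle\omega\wedge\omega\rangle=d\beta$ with $\beta$ smooth on $\overline Y$. Both $\beta\wedge\kappa^{n-2}$ and its differential are integrable on the complete manifold $Y$. Gaffney's version of Stokes' theorem \cite{Gaf} gives $\int_Y\langle\omega\wedge\omega\rangle\wedge\kappa^{n-2}=0$. The form $\omega-\omega_0$ is an $L^2$-limit of differentials of compactly supported forms, so we may replace $\omega$ by $\omega_0$ in this integral. The Hodge--Riemann relation for primitive $(1,1)$-forms now gives
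\[
0=\int_Y\langle\omega_0\wedge\omega_0\rangle\wedge\kappa^{n-2}=-(n-2)!\,\|\omega_0\|_{L^2}^2 .
\]
So $\omega_0=0$, and $[\omega]$ pairs trivially with $H_2(\Lambda;V)$.

In the cochain complex of a finite triangulation of $\overline Y$, which consists of Hilbert spaces, $[\omega]$ is thus represented by an element of the closure of the coboundaries. The $2$-coboundaries are closed because $\Lambda$ has property $T$; compare \cite[Theorem 17]{BS25}. Indeed, otherwise there would be unit $1$-cochains, orthogonal to all cocycles, whose coboundaries tend to zero. In the ultrapower of $V$ they would define a non-zero $1$-cocycle orthogonal to all coboundaries, contradicting the vanishing of $H^1$. Hence $[\omega]=0$.
\end{proof}

\subsection{Hecke operators}

\begin{lemma}\label{lem:hecke}
A real $L^2$ harmonic $2$-form on $Y$ whose periods vanish on all negligible cycles of $\Lambda$ is orthogonal to $\kappa$.
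\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of such forms $\eta$ with $\langle\eta,\kappa\rangle_{L^2}=1$. It is closed and convex, and we must show that it is empty.

For $g\in G\cap\SO(Q)(\Q)$ put $\Lambda_g=\Lambda\cap g^{-1}\Lambda g$ and
\[
T_g\eta=\frac1{[\Lambda:\Lambda_g]}\sum_{\lambda\in\Lambda_g\backslash\Lambda}(g\lambda)^*\eta .
\]
On a common finite cover of $Y$, with normalised volume, each summand has the same norm as $\eta$ and the same inner product with $\kappa$. Up to a constant, the period of $T_g\eta$ on a cycle is the period of $\eta$ on the cycle obtained by transferring it to $\Lambda_g$ and conjugating by $g$. By Lemma \ref{lem:transfer}, $T_g$ therefore maps $\mathcal C$ to itself. It does not increase norms.

If $\mathcal C$ is non-empty, its unique element $\eta$ of least norm is fixed by every $T_g$. By strict convexity of the norm, $g^*\eta=\eta$ for all $g$. The rational points are dense in $G$, so $\eta$ is $G$-invariant, and is thus a non-zero multiple of $\kappa$. This contradicts Proposition \ref{prop:cycle}.
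\end{proof}

\section{Stability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:dglt}, it suffices to show that every obstruction class of $\Gamma$ vanishes. Choose a finite-index subgroup of $\Gamma$ that is isomorphic to a neat arithmetic subgroup $\Lambda\leqslant G\cap\SO(Q)(\Q)$. It has property $T$. Restriction to a finite-index subgroup is injective on cohomology with coefficients in a real vector space, and it takes obstruction classes to obstruction classes. So it is enough to consider an obstruction class $\alpha\in H^2(\Lambda;V)$.

Let $\omega$ be the form given by Proposition \ref{prop:square}. It takes values in the closed invariant subspace of $V$ generated by the values of the obstruction cocycle, which is separable. By Proposition \ref{prop:hodge}(1), its harmonic part is $\kappa\otimes A+\omega_0$, with $A\in V^\Lambda$ and $\omega_0$ primitive.

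The real harmonic form
\[
\|A\|^2\kappa+\langle A,\omega_0\rangle
\]
has the same periods as the class $\langle A,\alpha\rangle$. These vanish on all negligible cycles by Proposition \ref{prop:invariant}, so the form is orthogonal to $\kappa$ by Lemma \ref{lem:hecke}. The primitive form $\langle A,\omega_0\rangle$ is also orthogonal to $\kappa$, and therefore $A=0$. Since $\langle\omega\wedge\omega\rangle$ is exact, Proposition \ref{prop:hodge}(2) gives $\alpha=0$.
\end{proof}

\begin{thebibliography}{DGLT20}

\bibitem[ALT26]{ALT} V. Alekseev, J. Liu and A. Thom, \emph{Spectral gap, internality of relative commutants, and non-hyperlinear groups}, arXiv:2609.37761.

\bibitem[BLSW23]{BLSW} U. Bader, A. Lubotzky, R. Sauer and S. Weinberger, \emph{Stability and instability of lattices in semisimple groups}, J. Anal. Math. 151 (2023); arXiv:2303.08943.

\bibitem[BS23]{BS23} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

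\bibitem[BS25]{BS25} U. Bader and R. Sauer, \emph{Higher property T and below-rank phenomena of lattices}, arXiv:2511.20192.

\bibitem[Bek07]{Bek} B. Bekka, \emph{Operator-algebraic superrigidity for $\mathrm{SL}_n(\Z)$, $n\geqslant3$}, Invent. Math. 169 (2007), 401--425.

\bibitem[BHV08]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[Bor74]{Bor} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 235--272.

\bibitem[BoS73]{BoS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

\bibitem[BW00]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., American Mathematical Society, 2000.

\bibitem[Bru02]{Bru} J. H. Bruinier, \emph{On the rank of Picard groups of modular varieties attached to orthogonal groups}, Compositio Math. 133 (2002), 49--63.

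\bibitem[Con76]{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem[CGM90]{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Conjecture de Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris S\'er. I 310 (1990), 273--277.

\bibitem[DG25]{DG} M. Dadarlat and F. Glebe, \emph{On Chern classes of almost representations}, arXiv:2509.23950.

\bibitem[DGLT20]{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky and A. Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020), e18.

\bibitem[Del78]{Del} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A 287 (1978), 203--208.

\bibitem[Gaf54]{Gaf} M. P. Gaffney, \emph{A special Stokes's theorem for complete Riemannian manifolds}, Ann. of Math. 60 (1954), 140--145.

\bibitem[Kit95]{Kit} A. Yu. Kitaev, \emph{Quantum measurements and the abelian stabilizer problem}, arXiv:quant-ph/9511026.

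\bibitem[Kun16]{Kun} G. Kun, \emph{On sofic approximations of property (T) groups}, arXiv:1606.04471.

\bibitem[Nay99]{Nay} A. Nayak, \emph{Optimal lower bounds for quantum automata and random access codes}, 40th Annual Symposium on Foundations of Computer Science (1999), 369--376.

\bibitem[Tho26]{Tho} A. Thom, \emph{Permutation stability of the integral special linear group and applications}, arXiv:2612.24298.

\bibitem[VZ84]{VZ} D. A. Vogan and G. J. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984), 51--90.

\end{thebibliography}

\end{document}
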